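\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{proposition}[lemma]{PROPOSITION}
\newtheorem{corollary}[lemma]{COROLLARY}
\newtheorem{theorem}[lemma]{THEOREM}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{REMARK}
\newtheorem{examples}[lemma]{EXAMPLES}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\osc}{\operatorname{osc}}

\title{Sharp Aleksandrov estimates and H\"older continuity\\ on products of symmetric Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L_1,\dots,L_n$ generate symmetric Markov processes, each acting on its own variable. We prove the Aleksandrov--Krylov estimate for $a_1L_1+\dots+a_nL_n$, where the rates $a_i\ge0$ are merely measurable and may degenerate. The only quantitative hypothesis is an integrability bound for the resolvent of each factor, so that jump processes and diffusions on fractals are included. The exponent is optimal. The proof rests on an inequality for products of arbitrary finite networks, which we deduce from Yau's theorem on products of Riemann surfaces. For uniformly elliptic rates, heat kernel bounds then yield the best exponent valid for all ellipticity constants, and H\"older continuity of harmonic functions.
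\end{abstract}

\section{Controlled processes on a product space}

Aleksandrov's estimate \cite{Al,Kr} bounds the weighted time which a diffusion spends in a set by the measure of that set, assuming neither continuity nor ellipticity of the coefficients. It underlies the theory of Krylov and Safonov \cite{KS}, and it is a long-standing question how much of it survives beyond second order operators on $\R^n$. On manifolds, the results of \cite{Ca,WZ} need curvature bounds. For jump operators, the estimates of \cite{CS,GS} involve the supremum of the right side, and there are counterexamples \cite{X}. The recent kinetic estimate \cite{LM} assumes uniform ellipticity. On fractals we know of no version.

Here we settle the question, with the optimal exponent, for operators
\begin{equation}\label{op}
a_1L_1+\dots+a_nL_n \qquad\text{on } E:=E_1\times\dots\times E_n,\qquad n\ge2,
\end{equation}
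where $L_i$ is a symmetric Markov generator on $E_i$ and each $a_i$ may depend on all variables.

Let $E_i$ be a locally compact separable metric space and $m_i$ a Radon measure on $E_i$ with full support. Let $(P^i_t)$ be a conservative Feller semigroup on $E_i$ which has a symmetric density $p^i_t(x,y)$ with respect to $m_i$. Its generator is $L_i$ and its resolvent is $R^i_\lambda$. We put $m:=m_1\otimes\dots\otimes m_n$ and let $P_t^i$ act on the $i$-th variable of functions on $E$. This gives commuting semigroups which are strongly continuous on $C_0(E)$ and on $L^1(m)$. Let $\D\subset C_0(E)$ be the intersection of the domains of their generators. For $0<m(U)<\infty$ we write
\[
\|f\|_{p,U}:=\Bigl(\frac1{m(U)}\int_U|f|^p\,dm\Bigr)^{1/p}.
\]

A \emph{controlled process} is an adapted c\`adl\`ag process $Z$ in $E$, on a filtered space satisfying the usual conditions, together with bounded progressively measurable \emph{rates} $a_i(t)\ge0$ such that
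\begin{equation}\label{mart}
\varphi(Z_t)-\int_0^t\sum_i a_i(s)L_i\varphi(Z_s)\,ds\quad\text{is a martingale for every }\varphi\in\D.
\end{equation}
It is \emph{$\Lambda$-elliptic} if $\Lambda^{-1}\le a_i\le\Lambda$ for all $i$. The law of $Z_0$ is arbitrary. We may therefore \emph{restart}: if $S$ is a stopping time and $G\subset\{S<\infty\}$ is an event in $\mathcal F_S$ of positive probability, then $Z_{S+\cdot}$ is a controlled process under $\PP(\cdot\mid G)$, with the shifted rates. The first entrance time into a set $F$ is denoted by $T_F$, and $\tau_U:=T_{U^c}$.

\begin{examples}\label{ex1}
1. Every solution of the martingale problem for (\ref{op}) with bounded Borel functions $a_i\ge0$ on $E$ is a controlled process. In particular this covers diagonal systems $dZ^i=\sigma_i(Z_-)\,dX^i$ with bounded Borel $\sigma_i$, driven by independent symmetric stable processes.

2. Given such functions $a_i$ and $\delta>0$, we obtain a controlled process from any starting point by running the factors independently on each interval $[k\delta,(k+1)\delta]$, at the speeds $a_i(Z_{k\delta})$.
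\end{examples}

\section{Main result}

We fix numbers $\lambda_i>0$ and non-empty relatively compact open sets $U_i\subset E_i$, and put $U:=U_1\times\dots\times U_n$. For $1\le q<\infty$ we consider the following property, which concerns one factor at a time.

\begin{itemize}
\item[(G$_q$)] There are $K_1,\dots,K_n>0$ such that, for all $i$ and all Borel sets $A\subset U_i$,
\[
\int_AR^i_{\lambda_i}1_A\,dm_i\le K_i\,m_i(A)\Bigl(\frac{m_i(A)}{m_i(U_i)}\Bigr)^{1/q}.
\]
\end{itemize}
Given a controlled process, let $e_t:=\exp\bigl(-\int_0^t\sum_i\lambda_ia_i(s)\,ds\bigr)$ and
\[
I(f):=\EE\int_0^\infty e_t\,\bigl(a_1(t)\cdots a_n(t)\bigr)^{1/n}f(Z_t)\,dt.
\]

\begin{theorem}\label{main}
Assume {\rm(G$_q$)} and let $K:=(K_1\cdots K_n)^{1/n}$. Let $Z$ be a controlled process with $Z_0\in U$, and let $f\ge0$ be a Borel function vanishing outside $U$.
\begin{itemize}
\item[\rm(1)] If $p>nq$, or if $q=1$ and $p=n$, then
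\[
I(f)\le C(n,p,q)\,K\,\|f\|_{p,U}.
\]
\item[\rm(2)] If the law of $Z_0$ is at most $H\,m/m(U)$, then $I(f)\le C(n,q)\,HK\,\|f\|_{n,U}$.
\end{itemize}
\end{theorem}

The proof is given in Sections \ref{sec-net} and \ref{sec-proof}. The analytic form of the theorem is a maximum principle.

\begin{corollary}
Assume {\rm(G$_q$)}, and let $p$ be as in {\rm(1)}. If $u\in\D$ and the function $f:=\prod_i\bigl((\lambda_iu-L_iu)^+\bigr)^{1/n}$ vanishes outside $U$, then $\sup_Uu\le C(n,p,q)K\|f\|_{p,U}$.
\end{corollary}

\begin{proof}
Let $g_i:=\lambda_iu-L_iu$. Where all $g_i$ are strictly positive, take $a_i$ proportional to $1/g_i$. Elsewhere let only one $a_i$ be non-zero, the first with $g_i\le0$. We normalize by $\sum\lambda_ia_i=1$. Then $\sum a_ig_i\le n(a_1\cdots a_n)^{1/n}f$. For the process of Example \ref{ex1}.2 starting at $x\in U$,
\[
u(x)=\EE\int_0^\infty e^{-t}\sum_ia_i(t)g_i(Z_t)\,dt\le nI(f)+o(1)\qquad(\delta\to0).
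\]
Indeed, for $g\in C_0(E)$, strong continuity applied to $g$ and $g^2$ shows that $\EE|g(Z_t)-g(Z_{k\delta})|\to0$, uniformly in $k$ and $t\in[k\delta,(k+1)\delta]$.
\end{proof}

\begin{remark}\label{dim}
Suppose that $p^i_t\le Ct^{-\nu_i/2}$ for $t\le1$. Since $P^i_t1_A\le1$, we have $P^i_t1_A\le(C(t\wedge1)^{-\nu_i/2}m_i(A))^{1/q}$. So (G$_q$) holds for every $q\ge1$ with $q>\max_i\nu_i/2$, and (1) holds whenever
\begin{equation}\label{range}
p\ge n\quad\text{and}\quad p>\frac n2\max_i\nu_i.
\end{equation}
Neither threshold can be lowered (Section \ref{sec-ex}). For $L_i=d^2/dx_i^2$ we recover the classical estimate for diagonal matrices, with $p=n$. For Laplacians on $\mathbb C$ we get the range $p>n$ of Ko\l odziej's estimate for the complex Monge--Amp\`ere equation \cite{Ko}.
\end{remark}

\section{Yau's theorem implies an inequality for networks}\label{sec-net}

A \emph{network} is a finite set $V$ with symmetric conductances $c(x,y)\ge0$, $x\ne y$, whose graph is connected. We write $\Delta v(x):=\sum_yc(x,y)(v(y)-v(x))$. On a product of networks, or of surfaces, $\Delta_i$ is the Laplacian in the $i$-th variable.

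\begin{theorem}\label{net}
Let $V_1,\dots,V_n$ be networks, and let $\theta_i\colon V_i\to[0,\infty)$ have sum $t_i>0$. Then every real function $u$ on $V:=V_1\times\dots\times V_n$ satisfies
\[
\sum_{x\in V}\ \prod_{i=1}^n\bigl(\theta_i(x_i)+\Delta_iu(x)\bigr)^+\ge t_1\cdots t_n.
\]
\end{theorem}

On $\mathbb Z^n$, inequalities of this kind come from the volume of subdifferentials \cite{La,KT}. A general network has no affine functions, and we use the following theorem of Yau \cite{Y} instead. \emph{If $(S,\omega)$ is a compact connected K\"ahler manifold of complex dimension $n$ and $\Omega$ is a smooth positive volume form with $\int\Omega=\int\omega^n$, then there is a smooth function $\phi$ with $\omega+dd^c\phi>0$ and $(\omega+dd^c\phi)^n=\Omega$.} Comparison with an auxiliary Monge--Amp\`ere equation is a known device (see \cite{Se,GPT}), and so is the approximation of graphs by manifolds (see \cite{CdV}).

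\begin{lemma}\label{surf}
Let $S_1,\dots,S_n$ be closed connected oriented Riemannian surfaces, and let $\vartheta_i\in C^\infty(S_i)$ have integral $t_i>0$. Then, for every smooth function $w$ on $S:=S_1\times\dots\times S_n$,
\[
\int_S\prod_i(\vartheta_i+\Delta_iw)^+\ge t_1\cdots t_n.
\]
\end{lemma}

\begin{proof}
Adding functions of one variable to $w$, we may assume that the $\vartheta_i$ are positive constants. Each $S_i$ is a Riemann surface. Let $\omega_i$ be its area form, and normalize $dd^c$ by $dd^c\psi=(\Delta\psi)\,\omega_i$ on $S_i$. Then $\omega:=\sum\vartheta_i\omega_i$ is a K\"ahler form on $S$.

Let $g>\prod(\vartheta_i+\Delta_iw)^+$ be smooth and $b:=t_1\cdots t_n/\int g$. Let $\phi$ be given by Yau's theorem for $\Omega=n!\,bg\,\omega_1\wedge\dots\wedge\omega_n$. In a unitary frame adapted to the product, $\omega+dd^c\phi$ is a positive definite Hermitian matrix with determinant $bg$ and diagonal entries $\vartheta_i+\Delta_i\phi$. At a maximum point of $\phi-w$ we have $\Delta_i\phi\le\Delta_iw$ for all $i$. At that point, by Hadamard's inequality,
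\[
bg\le\prod_i(\vartheta_i+\Delta_i\phi)\le\prod_i(\vartheta_i+\Delta_iw)^+<g.
\]
So $b<1$, that is, $\int g>t_1\cdots t_n$. Now take the infimum over $g$.
\end{proof}

Next we turn a network $(V,c)$ into a surface. For $x\in V$ choose a compact connected oriented Riemannian surface $S_x$ with one boundary circle $\gamma_{xy}$ for each neighbor $y$ of $x$. Near each of these circles, $S_x$ is to be a flat cylinder of circumference $1$. Choose a smooth $\eta_x\ge0$ with integral $1$ and compact support in the interior of $S_x$. For $\ve>0$, join $\gamma_{xy}$ to $\gamma_{yx}$ by a flat cylinder of circumference $1$ and length $(\ve c(x,y))^{-1}$, respecting orientations. The result is a closed connected oriented surface $S^\ve$.

Fix $o\in V$. Given $v\colon V\to\R$, we have $\sum_x\Delta v(x)=0$. So there is a unique $T^\ve v\in C^\infty(S^\ve)$ with
\[
\Delta T^\ve v=\ve\sum_x\Delta v(x)\,\eta_x,\qquad\int\eta_o\,T^\ve v=v(o).
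\]
The map $T^\ve$ is linear and $T^\ve1=1$.

\begin{lemma}\label{conv}
As $\ve\to0$, $T^\ve v$ tends to the constant $v(x)$ in $L^k(S_x)$, for all $x\in V$ and $k<\infty$.
\end{lemma}

\begin{proof}
Let $w_0$ equal $v(x)$ on $S_x$ and be linear along the cylinders. For $\varphi\in W^{1,2}(S^\ve)$ let $\varphi_x:=\int\eta_x\varphi$, and let $\varphi_{xy}$ be the mean of $\varphi$ on $\gamma_{xy}$. Summing over ordered pairs of neighbors,
\begin{align*}
\int\nabla T^\ve v\cdot\nabla\varphi&=\ve\sum_{x,y}c(x,y)(v(x)-v(y))\,\varphi_x,\\
\int\nabla w_0\cdot\nabla\varphi&=\ve\sum_{x,y}c(x,y)(v(x)-v(y))\,\varphi_{xy}.
\end{align*}
The trace and Poincar\'e inequalities on the fixed surface $S_x$ give $|\varphi_x-\varphi_{xy}|\le C\|\nabla\varphi\|_2$, with $C$ independent of $\ve$. Hence $\varphi:=T^\ve v-w_0$ satisfies $\|\nabla\varphi\|_2\le C\ve$. By the Cauchy--Schwarz inequality on a cylinder,
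\[
|\varphi_{xy}-\varphi_{yx}|\le(\ve c(x,y))^{-1/2}\|\nabla\varphi\|_2\le C\sqrt\ve.
\]
Since $\varphi_o=0$ and $V$ is connected, $\varphi_x\to0$ for every $x$. So $\varphi\to0$ in $W^{1,2}(S_x)$, and this space embeds into $L^k(S_x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{net}]
We apply Lemma \ref{surf} to the surfaces $S_i^\ve$, with $w:=(T_1^\ve\otimes\dots\otimes T_n^\ve)u$ and $\vartheta_i:=\ve\sum_{y\in V_i}\theta_i(y)\eta_y$. The integrand vanishes outside the blocks $S_{x_1}\times\dots\times S_{x_n}$, $x\in V$. On such a block, $\vartheta_i+\Delta_iw=\ve\,\eta_{x_i}F^\ve_{i,x}$. Here $F^\ve_{i,x}$ is obtained from $\theta_i+\Delta_iu$ by freezing the $i$-th variable at $x_i$ and applying $T^\ve_j$ in the other variables. Thus
\[
\sum_{x\in V}\int\prod_i\eta_{x_i}\,(F_{i,x}^\ve)^+\ge t_1\cdots t_n.
\]
By Lemma \ref{conv}, $F^\ve_{i,x}$ tends to $\theta_i(x_i)+\Delta_iu(x)$ in $L^n$ of the block. We let $\ve\to0$.
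\end{proof}

A first consequence is an analogue, for arbitrary reversible chains, of the inequalities of Gagliardo and Serre (see \cite{Se}). Equality holds for constant rates.

\begin{corollary}
Let $m_i$ be a strictly positive probability measure on a network $V_i$, and $L_i:=m_i^{-1}\Delta_i$. Let $a_i\colon V\to(0,\infty)$ be arbitrary, and let $g\,m$ be the stationary law of $\sum a_iL_i$. Then
\[
\bigl\|(a_1\cdots a_n)^{1/n}g\bigr\|_{L^{n/(n-1)}(m)}\le\prod_i\Bigl(\int a_ig\,dm\Bigr)^{1/n}.
\]
\end{corollary}

\begin{proof}
Let $\rho_i:=a_ig$. Moving constant factors from $a_i$ to $L_i$, we may assume that $\int\rho_i\,dm=1$. Let $f:=(\rho_1\cdots\rho_n)^{1/(n-1)}$ and $s:=\int f\,dm$. The generator $\sum\rho_iL_i$ is irreducible with stationary law $m$, so there is $u$ with $\sum\rho_i(s+L_iu)=nf$. The inequality of arithmetic and geometric means gives $\prod(s+L_iu)^+\le f$. By Theorem \ref{net} with $\theta_i=sm_i$, we get $s^n\le s$, that is, $s\le1$.
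\end{proof}

\section{The network inequality implies the Aleksandrov estimate}\label{sec-proof}

Let $p$ be as in Theorem \ref{main}(1). We choose $\gamma\in[0,1)$ and $\zeta\in(0,1)$ with $\zeta\gamma\ge1-1/q$. If $q=1$ we take $\gamma=0$, and otherwise we take $\gamma<1-n/p$. In this section $c$ and $C$ depend only on $n,p,q$. Given $\eta\in(0,1)$, let
\[
\alpha_*:=\bigl((1-\zeta)^n\eta\bigr)^{1/\zeta}.
\]

We first work on networks $V_i=W_i\cup\{\partial\}$. Let $m_i$ be a strictly positive measure on $W_i$, and let $U_i\subset W_i$ have measure $1$. The products are denoted by $V,W,U,m$. For $B\subset W_i$ let $\cp_i(B)$ be the infimum of $\En_i(v,v):=-\sum v\,\Delta_iv$ over all $v$ on $V_i$ with $v(\partial)=0$ and $v\ge1$ on $B$. We assume that, for some $\kappa>0$,
\begin{align}
c_i(x,\partial)&\ge\kappa\,m_i(x)&&\text{for all }x\in W_i,\label{kill}\\
\cp_i(B)&\ge\tfrac12\,m_i(B)^{1-1/q}&&\text{for all }B\subset U_i\text{ with }m_i(B)\ge\alpha_*.\label{cap}
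\end{align}

If $w$ is a function on $V_i$ with $\Delta_iw\le t1_{\{\partial\}}$, then
\begin{equation}\label{one}
w\ge w(\partial)\quad\text{and}\quad\min_Bw\le w(\partial)+t/\cp_i(B)\qquad(\emptyset\ne B\subset W_i).
\end{equation}
The first statement is the minimum principle. For the second, let $w(\partial)=0$ and $s:=\min_Bw$. Then $s^2\cp_i(B)\le\En_i(w\wedge s,w)\le s\sum_{W_i}(-\Delta_iw)=s\,\Delta_iw(\partial)\le st$.

\begin{lemma}\label{contact}
Let $v\colon V\to\R$ satisfy $v\le0$ outside $W$, and $v\ge\sigma>0$ on a set $A\subset U$ with $m(A)\ge\eta$. Then
\[
\sum_{\{v>0\}}\prod_i(-\Delta_iv)^+\ge c\,\sigma^n\,m(A)^\gamma.
\]
\end{lemma}

\begin{proof}
We first describe the shape of $A$. Let $A_n:=A$. Given $A_i\subset U_1\times\dots\times U_i$, let $A_{i-1}(\alpha)$ be the set of all $(x_1,\dots,x_{i-1})$ over which the fiber of $A_i$ has $m_i$-measure at least $\alpha$. We write $|\cdot|$ for the product measures, the empty product being a point of mass $1$. Then
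\[
\int_0^1|A_{i-1}(\alpha)|\,d\alpha=|A_i|=\int_0^1(1-\zeta)\alpha^{-\zeta}|A_i|\,d\alpha.
\]
So there is $\alpha_i\in(0,1]$ such that $A_{i-1}:=A_{i-1}(\alpha_i)$ has measure at least $(1-\zeta)\alpha_i^{-\zeta}|A_i|$. In the end $A_0\ne\emptyset$ and
\begin{equation}\label{shape}
(\alpha_1\cdots\alpha_n)^\zeta\ge(1-\zeta)^nm(A).
\end{equation}
In particular, $\alpha_i\ge\alpha_*$ for every $i$.

Let $t_i:=\sigma\alpha_i^{1-1/q}/(4n)$ and $\theta_i:=t_i1_{\{\partial\}}$. Consider the functions $w\ge v$ on $V$ such that $\Delta_iw\le\theta_i$ for all $i$. Large constants belong to this class, and so does its pointwise infimum, which we now call $w$. Where $w>v$, one of the $n$ inequalities is an equality, since otherwise $w$ could be lowered at that point. Theorem \ref{net}, applied to $-w$, therefore gives
\begin{equation}\label{mass}
\sum_{\{w=v\}}\prod_i(\theta_i-\Delta_iw)\ge t_1\cdots t_n.
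\end{equation}

By (\ref{cap}), (\ref{one}) and descending induction on $i$,
\[
w(x_1,\dots,x_i,\partial,\dots,\partial)\ge\sigma-(n-i)\frac\sigma{2n}\qquad\text{for }(x_1,\dots,x_i)\in A_i.
\]
Using the first part of (\ref{one}) in each variable, we get $w\ge w(\partial,\dots,\partial)\ge\sigma/2$ on $V$. Hence $\{w=v\}\subset\{v>0\}\subset W$. On $\{w=v\}$ we thus have $\theta_i=0$ and $0\le-\Delta_iw\le-\Delta_iv$. The claim follows from (\ref{shape}) and (\ref{mass}).
\end{proof}

We extend functions on $W$ by zero and put $\mathsf A_iu:=-m_i^{-1}\Delta_iu$ on $W$. These operators are symmetric on $L^2(W,m)$. The next proof uses De Giorgi's iteration of level sets, in the way it is used for Monge--Amp\`ere equations in \cite{Ko,GPT}.

\begin{proposition}\label{finite}
Let $r_1,\dots,r_n>0$ on $W$, let $f\ge0$ vanish outside $U$, and $M:=\|f\|_\infty/\kappa$. There is a function $0\le u\le M$ on $W$ such that
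\begin{gather}
n\int f\,(r_1\cdots r_n)^{1/n}\,dm=\int u\sum_i\mathsf A_ir_i\,dm,\label{dual}\\
m\bigl(U\cap\{u>C\|f\|_{p,U}\}\bigr)\le\eta,\qquad\int_Uu\,dm\le C\|f\|_{n,U}+M\eta.\label{level}
\end{gather}
\end{proposition}

\begin{proof}
We may assume that $f\ne0$. By (\ref{kill}) and the maximum principle, the equation $\sum r_i\mathsf A_iu=nf(r_1\cdots r_n)^{1/n}$ has a unique solution, and $u\ge0$. Integration gives (\ref{dual}). By the inequality of arithmetic and geometric means, $\prod(\mathsf A_iu)^+\le f^n$. At a maximum point of $u$ we have $\mathsf A_iu\ge\kappa u$ for all $i$, so $u\le M$.

Let $\mu(s):=m(U\cap\{u>s\})$. If $s\ge0$, $\sigma>0$ and $\mu(s+\sigma)\ge\eta$, then Lemma \ref{contact} for $v=u-s$ gives
\begin{equation}\label{dg}
c\,\sigma^n\mu(s+\sigma)^\gamma\le\int_{\{u>s\}}f^n\,dm\le\|f\|_{p,U}^n\,\mu(s)^{1-n/p}.
\end{equation}
Taking $s=0$ we see that $\mu(\sigma)\le\eta+\min\{1,C\|f\|^n_{n,U}\sigma^{-n}\}$. Since $n\ge2$, integration over $(0,M)$ yields the second part of (\ref{level}).

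If $\gamma=0$, the case $s=0$ also yields the first part. Otherwise $\delta:=1-n/p-\gamma>0$. Let $s_0:=0$ and $s_{k+1}:=s_k+C_1\|f\|_{p,U}2^{-k\delta/n}$, where $cC_1^n>2$. By (\ref{dg}) and induction, $\mu(s_k)\le\max\{\eta,2^{-k}\}$ for all $k$. Since $\sup_ks_k\le C\|f\|_{p,U}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (2) we take $p:=2nq$. Multiplying $m_i$ by a constant, and replacing $(L_i,\lambda_i,a_i)$ by $(K_iL_i,K_i\lambda_i,a_i/K_i)$, we may assume that $m_i(U_i)=K_i=1$. The measures
\[
\rho_i(g):=\EE\int_0^\infty e_t\,a_i(t)\,g(Z_t)\,dt
\]
satisfy $\sum\lambda_i\rho_i(1)\le1$. So $I$ is a finite measure, and it suffices to consider continuous $f\ge0$ with compact support in $U$. By (\ref{mart}),
\begin{equation}\label{adj}
\sum_i\rho_i\bigl((\lambda_i-L_i)\varphi\bigr)\le\EE\varphi(Z_0)\qquad\text{for }0\le\varphi\in\D.
\end{equation}

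1) \emph{Smoothing.} Let $P_\ve:=P^1_\ve\cdots P^n_\ve$. Let $\rho_i^\ve,\nu^\ve\in L^1(m)$ be the densities of the images under $P_\ve$ of $\rho_i$ and of the law of $Z_0$. For $0<h\le\alpha_*^{1/q}$ put
\[
J_i:=\bigl(1+h(\lambda_i-L_i)\bigr)^{-1},\qquad\mathsf A_i^h:=h^{-1}(1-J_i)=(\lambda_i-L_i)J_i.
\]
The kernel $J_i$ is symmetric and $J_i1=(1+h\lambda_i)^{-1}$. On $L^2(m_i)$, the operator $\mathsf A_i^h$ is bounded and positive definite, with inverse $R^i_{\lambda_i}+h$. Define $r_i:=\bigl(\prod_{j\ne i}J_j\bigr)\rho_i^\ve$ and $\nu:=J_1\cdots J_n\nu^\ve$. Taking $\varphi=J_1\cdots J_nP_\ve g$ in (\ref{adj}), with $0\le g\in C_0(E)$, we obtain
\begin{equation}\label{adj2}
\sum_i\mathsf A^h_ir_i\le\nu\qquad m\text{-a.e.}
\end{equation}

2) \emph{Discretization.} Let $W_i$ be a finite family of disjoint relatively compact Borel sets of positive measure in $E_i$, called cells, such that $U_i$ is a union of cells up to a null set. For distinct cells $x,y$ let
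\[
c_i(x,y):=h^{-1}\langle1_x,J_i1_y\rangle,\qquad c_i(x,\partial):=h^{-1}\Bigl(m_i(x)-\sum_{z\in W_i}\langle1_x,J_i1_z\rangle\Bigr).
\]
Then (\ref{kill}) holds with $\kappa:=\min_i\lambda_i/(1+\lambda_i)$. We identify functions on $W$ with step functions on $E$. Let $\Pi$ be the operator which averages over products of cells and gives $0$ elsewhere. On step functions, $\mathsf A_i=\Pi\mathsf A_i^h$, and $\En_i(v,v)=\langle v,\mathsf A_i^hv\rangle$. If $v\ge1$ on a union of cells $B\subset U_i$, then the Cauchy--Schwarz inequality and (G$_q$) give
\[
m_i(B)^2\le\En_i(v,v)\,\langle1_B,(R^i_{\lambda_i}+h)1_B\rangle\le\En_i(v,v)\,m_i(B)\bigl(m_i(B)^{1/q}+h\bigr).
\]
So (\ref{cap}) holds.

3) \emph{Passage to the limit.} Let the cells shrink and exhaust $E_i$, so that $\Pi$ tends strongly to the identity on $L^1(m)$. We apply Proposition \ref{finite} to $\Pi f$ and to strictly positive functions $r_i'$ on $W$ with $\|r_i'-\Pi r_i\|_1\to0$. Averaging does not increase the norms of $f$, and $\sum\mathsf A_ir_i'\to\sum\mathsf A_i^hr_i$ in $L^1(m)$. By (\ref{dual}), (\ref{adj2}) and Fatou's lemma, $n\int f(r_1\cdots r_n)^{1/n}dm\le\limsup\int u\nu\,dm$. Since $\int\nu\,dm=1$, (\ref{level}) shows that, with $M:=\|f\|_\infty/\kappa$,
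\[
n\int f(r_1\cdots r_n)^{1/n}\,dm\le C\|f\|_{p,U}+M\sup_{m(N)\le\eta}\int_N\nu\,dm+M\int_{U^c}\nu\,dm.
\]
In case (2) we have $\nu\le H$, and the first two terms on the right may be replaced by $H(C\|f\|_{n,U}+M\eta)$.

As $h\to0$, $r_i\to\rho_i^\ve$ and $\nu\to\nu^\ve$ in $L^1(m)$. We let first $h$ and then $\eta$ tend to $0$. By H\"older's inequality,
\[
I(P_\ve f)\le\int f\,(\rho_1^\ve\cdots\rho_n^\ve)^{1/n}\,dm\le C\|f\|_{p,U}+M\,\EE P_\ve1_{U^c}(Z_0),
\]
with $CH\|f\|_{n,U}$ in place of $C\|f\|_{p,U}$ in case (2). As $\ve\to0$, we have $P_\ve f\to f$ uniformly. The last term tends to $0$, because $U$ is open and $Z_0\in U$.
\end{proof}

\section{An application to elliptic rates using heat kernel bounds}\label{sec-ell}

Suppose now that closed balls in each $(E_i,d_i)$ are compact. We give $E$ the metric $d:=\max_id_i$, so that its open balls $B(x,r)$ are products of balls $B_i(x_i,r)$. We consider the following properties, with constants $\beta,Q,C_0>0$.

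\begin{itemize}
\item[(H$_1$)] $m(B(x,R))\le C_0(R/r)^{\beta Q}m(B(x,r))$ for all $x\in E$ and $0<r\le R$.
\item[(H$_2$)] For all $i$, all $x,y\in E_i$ and all $t,r>0$,
\[
p_t^i(x,y)\le\frac{C_0}{m_i(B_i(x,t^{1/\beta}))}\quad\text{and}\quad P^i_t1_{B_i(x,r)^c}(x)\le\frac{C_0t}{r^\beta}.
\]
\item[(H$_3$)] There is a decreasing function $\ell\colon[0,\infty)\to(0,\infty)$ such that, for all $i$, all $x,y\in E_i$ and all $t>0$,
\[
p^i_t(x,y)\ge\frac{\ell(d_i(x,y)^\beta/t)}{m_i(B_i(x,t^{1/\beta}))}.
\]
\end{itemize}
Factors with different exponents $\beta_i$ are covered by taking $\beta:=\max\beta_i$ and the metrics $d_i^{\beta_i/\beta}$. In this section (H$_1$) and (H$_2$) are always assumed, and all processes are $\Lambda$-elliptic. Constants may depend on $n$, $\Lambda$ and the data in the hypotheses used.

Ellipticity allows us to replace the largest dimension in (\ref{range}) by the mean dimension. The exponent still does not depend on $\Lambda$.

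\begin{theorem}\label{elliptic}
Let $p\ge n$ and $p>Q$. There is $C_p$ such that, for every ball $B=B(y,R)$, every $\Lambda$-elliptic process and every Borel function $f\ge0$ vanishing outside $B$,
\[
\EE\int_0^{R^\beta}f(Z_t)\,dt\le C_p\,R^\beta\,\|f\|_{p,B}.
\]
\end{theorem}

A bounded Borel function $u$ on $E$ is called \emph{$\Lambda$-harmonic} on an open set $\Omega$ if, for every $x\in\Omega$, there is a $\Lambda$-elliptic process with $Z_0=x$ and the following property: $u(x)=\EE u(Z_S)$ whenever $S$ is a bounded stopping time and $S\le\tau_{\Omega'}$ for an open set $\Omega'$ with compact closure in $\Omega$. This includes the bounded harmonic functions of any strong Markov solution of the martingale problem for (\ref{op}) with Borel coefficients in $[\Lambda^{-1},\Lambda]$.

\begin{theorem}\label{holder}
Assume also {\rm(H$_3$)}. There are $C,\sigma>0$ such that every function $u$ which is $\Lambda$-harmonic on a ball $B(y,R)$ satisfies
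\[
|u(x)-u(y)|\le C\|u\|_\infty\bigl(d(x,y)/R\bigr)^\sigma\qquad\text{for all }x\in B(y,R).
\]
\end{theorem}

Both proofs use the following lemma.

\begin{lemma}\label{basic}
Let $U=B(y,r)$ and $p_0:=2n(Q+1)$, and let $f\ge0$ vanish outside $U$.
\begin{itemize}
\item[\rm(1)] If $d(Z_0,y)\le r/4$, then $\PP[\tau_U\le t]\le C(t/r^\beta)^{1/2}$ for all $t>0$.
\item[\rm(2)] If $Z_0\in U$, then $\EE\int_0^{r^\beta}f(Z_t)\,dt\le Cr^\beta\|f\|_{p_0,U}$.
\item[\rm(3)] If, moreover, the law of $Z_0$ is at most $Hm/m(U)$, then the same expectation is at most $CHr^\beta\|f\|_{n,U}$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $0\le g_i\le1$ be continuous, equal to $1$ on $B_i(y_i,r/2)$ and to $0$ outside $B_i(y_i,3r/4)$. For $\mu>0$ let $\varphi:=\bigotimes_i\mu R^i_\mu g_i\in\D$. Then $0\le\varphi\le1$ and $|L_i\varphi|\le\mu$. By (H$_2$), $\varphi(Z_0)\ge1-C/(\mu r^\beta)$, whereas $\varphi\le C/(\mu r^\beta)$ outside $U$. Stopping (\ref{mart}) at $t\wedge\tau_U$, we get $\PP[\tau_U\le t]\le C/(\mu r^\beta)+n\Lambda\mu t$. Now take $\mu:=(tr^\beta)^{-1/2}$.

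(2), (3) Let $q:=Q+1$, $x\in U_i$ and $A\subset U_i$. By (H$_1$), (H$_2$) and $P^i_t1_A\le1$,
\[
P_t^i1_A(x)\le C\bigl((1+r^\beta/t)^Q\,m_i(A)/m_i(U_i)\bigr)^{1/q}.
\]
So (G$_q$) holds with $\lambda_i=r^{-\beta}$ and $K_i=Cr^\beta$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}]
We may assume that $f$ is bounded. Let $N(r)\le r^\beta\|f\|_\infty$ be the supremum of $\EE\int_0^{r^\beta}f(Z_t)\,dt$ over all $\Lambda$-elliptic processes. By Lemma \ref{basic}(1), there is $k\ge4$ such that a process starting in any ball $B(x,\varrho)$ leaves $B(x,k\varrho)$ by time $\varrho^\beta$ with probability at most $1/8$. Fix $0<\kappa\le1/k$ with $\kappa^{\beta(1-Q/p)}\le1/4$. We claim that
\begin{equation}\label{rec}
N(r)\le2N(\kappa r)+C_pR^\beta(r/R)^{\beta(1-Q/p)}\|f\|_{p,B}\qquad(0<r\le R).
\end{equation}
Since $2^jN(\kappa^jR)\to0$, iteration of (\ref{rec}) proves the theorem.

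Let $s:=\kappa r$. Conditioning on $Z_0$, we need only consider processes starting in a single ball $B(x,s)$. Put $U':=B(x,ks)\subset B(x,r)$ and $U:=B(x,kr)$. We adjoin to $\mathcal F_0$ an independent time $T$ which is uniform on $[0,s^\beta]$. By Lemma \ref{basic}(2),
\[
\PP[Z_T\in A]\le C\bigl(m(A)/m(U')\bigr)^{1/p_0}\qquad\text{for }A\subset U'.
\]
So the law of $Z_T$ has a density $g$ on $U'$ with respect to $m/m(U')$, and $\PP[Z_T\in U',\,g(Z_T)>H]\le CH^{-1/p_0}$. For a suitable constant $H$, the event $G:=\{Z_T\in U',\,g(Z_T)\le H\}$ therefore has probability at least $3/4$.

The time before $T$ contributes at most $N(s)$. Restarting at $T$, the event $G^c$ contributes at most $N(r)/4$. On $G$, the restarted process begins in $B(x,r)$ with a law which is at most $C_p\,m/m(U)$, by (H$_1$). Before it leaves $U$, it contributes at most $C_pr^\beta\|f\|_{n,U}$, by Lemma \ref{basic}(3). Afterwards it contributes at most $N(r)/8$. Finally, either $U$ is disjoint from $B$ or $m(B)\le C(R/r)^{\beta Q}m(U)$. In both cases
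\[
\|f\|_{n,U}\le\|f\|_{p,U}\le C(R/r)^{\beta Q/p}\|f\|_{p,B}.
\]
Taking the supremum and absorbing $3N(r)/8$, we obtain (\ref{rec}).
\end{proof}

From now on we assume (H$_3$). Since no chain rule is available, we use a product of functions of one variable as a barrier.

\begin{lemma}\label{dense}
For every $\ve\in(0,1)$ there are $\delta,c,\Theta>0$ with the following property. If $Z_0\in B(y,r)$, $F$ is closed and $m(B(y,\ve r)\setminus F)\le\delta\,m(B(y,\ve r))$, then $\PP[T_F\le\Theta r^\beta]\ge c$.
\end{lemma}

\begin{proof}
Here constants may depend on $\ve$. Let $s:=\ve r/4$, $B'=\prod B_i':=B(y,s)$ and $T:=T_{B'}$. The $i$-th semigroup, killed on leaving $B'_i$, is symmetric and, by (H$_2$), Hilbert--Schmidt on $L^2(B_i')$. Let $e^{-\kappa_it}$ be its top eigenvalue and $\phi_i\ge0$ a corresponding eigenfunction, extended by zero. By Lemma \ref{basic}(1) with constant rates, the killed process survives for a time $cs^\beta$ with probability at least $1/2$ if it starts in $B_i(y_i,s/4)$. Testing with the function $1$ and using (H$_1$), we get $\kappa_i\le Cr^{-\beta}$. So, by (H$_2$), we may normalize $\phi_i$ such that $\phi_i\le1$ and $\int\phi_i\,dm_i\ge c\,m_i(B_i')$.

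Let $\mu:=\Lambda(r^{-\beta}+\Lambda\sum\kappa_i)$, $\psi_i:=\mu R^i_\mu\phi_i$ and $\psi:=\bigotimes\psi_i$. Then $0<\psi\le1$, and $\psi\ge c$ on $B(y,r)$, by (H$_3$). Moreover $(\mu+\kappa_i)\psi_i\ge\mu\phi_i$ almost everywhere. This holds everywhere once we set $\phi_i:=0$ on a null set, which does not change $\psi_i$. Thus $v_i:=\mu(\psi_i-\phi_i)/\psi_i$ satisfies $v_i\ge-\kappa_i$ on $E_i$, and $v_i=\mu$ outside $B_i'$. Before time $T$ some coordinate lies outside its ball, and hence
\[
\EE\bigl[e^{-T/r^\beta}\psi(Z_T)\bigr]-\EE\psi(Z_0)=\EE\int_0^Te^{-t/r^\beta}\Bigl(\sum_ia_i(t)v_i(Z^i_t)-r^{-\beta}\Bigr)\psi(Z_t)\,dt\ge0.
\]
The identity is linear in each $\phi_i$. It follows from (\ref{mart}) if $\phi_i\in C_0(E_i)$, and then for bounded Borel $\phi_i$ by a monotone class argument. So $\EE e^{-T/r^\beta}\ge c$, and therefore $\PP[T\le\Theta_1r^\beta]\ge c/2$ for some $\Theta_1$.

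We restart at $T$. Let $U:=B(y,\ve r)$. By Lemma \ref{basic}(1), there is $t_0=c'(\ve r)^\beta$, $c'\le1$, such that the new process stays in $U$ until $t_0$ with probability at least $3/4$. By Lemma \ref{basic}(2), it stays in $U\setminus F$ until $t_0$ with probability at most $C\delta^{1/p_0}$. For small $\delta$, it therefore hits $F$ by time $t_0$ with probability at least $1/2$.
\end{proof}

\begin{proposition}\label{hit}
For every $b\in(0,1)$ there are $c,\Theta>0$ such that $\PP[T_F\le\Theta r^\beta]\ge c$ whenever $Z_0\in B=B(y,r)$ and $F$ is a closed subset of $B$ with $m(F)\ge b\,m(B)$.
\end{proposition}

\begin{proof}[Proof {\rm(a covering argument as in \cite{KS})}]
By (H$_1$) and \cite[Theorem 2.2]{HK}, there are $\xi,c_1\in(0,1)$, $C_1\ge1$ and nested countable Borel partitions of $E$, indexed by $j\in\mathbb Z$, whose members $D$ (cubes of generation $j$) satisfy $B(z_D,c_1\xi^j)\subset D\subset B(z_D,C_1\xi^j)$. The ball $D^*:=B(z_D,3C_1\xi^{j-1})$ contains the closure of the parent of $D$. Choose $k$ with $\xi^{k+1}<r\le\xi^k$. By Lemma \ref{dense} and (H$_1$), there are $\theta,c_2\in(0,1)$ and $\Theta_2>0$ such that, for all cubes $D$ of generation at least $k$ and all closed sets $A$,
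\begin{equation}\label{cube}
m(A\cap D)>\theta\,m(D)\ \text{ and }\ Z_0\in D^*\quad\Longrightarrow\quad\PP[T_A\le\Theta_2r^\beta]\ge c_2.
\end{equation}
By (H$_1$), some cube $D_0$ of generation $k$ satisfies $m(F\cap D_0)\ge c_3b\,m(D_0)$, and then $B\subset D_0^*$. So it suffices to prove the following for every $l\ge1$: if $A$ is closed, $m(A\cap D_0)>\theta^lm(D_0)$ and $Z_0\in D_0^*$, then $\PP[T_A\le l\Theta_2r^\beta]\ge c_2^l$.

If $m(A\cap D_0)>\theta m(D_0)$, in particular if $l=1$, this follows from (\ref{cube}). Otherwise consider the maximal subcubes of $D_0$ in which $A$ has density greater than $\theta$. By martingale convergence they cover almost all of $A\cap D_0$. In their parents, $A$ has density at most $\theta$. The union of the parents is the disjoint union of the maximal ones, so its measure exceeds $\theta^{l-1}m(D_0)$. The same is true for finitely many of the parents. Let $A'$ be the union of their closures. We apply the induction hypothesis to $A'$, restart at $T_{A'}$, and use (\ref{cube}).
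\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
We use the iteration of oscillations with tail terms from \cite[Theorem 4.1]{BL} and \cite[Theorem 2.3]{Ha}. Let $c\le1$ and $\Theta$ be given by Proposition \ref{hit} for $b=1/3$, and let $\omega:=1-c/4$. Assume that $\|u\|_\infty=1$. For $0<\varrho\le1/4$, to be chosen, let $B_j:=B(y,\varrho^jR/2)$ for $j\ge0$, and $B_{-1}:=E$. It suffices to show that $\osc_{B_j}u\le2\omega^j$ for all $j$. This is clear for $j\le0$.

Suppose that it holds for all $j\le k$, where $k\ge0$. Then, for a suitable sign and a suitable constant, $g:=\pm u+\text{const}$ satisfies $0\le g\le2\omega^k$ on $B_k$, and $g\ge\omega^k$ on a closed set $F\subset B_{k+1}$ with $m(F)\ge m(B_{k+1})/3$. Moreover, $g\ge-2\omega^{j-1}$ on $B_{j-1}$ for $0\le j\le k$.

Let $x\in B_{k+1}$, let $Z$ be the process associated with $x$, and let $r$ be the radius of $B_{k+1}$. By Lemma \ref{basic}(1),
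\[
\pi_j:=\PP[\tau_{B_j}\le\Theta r^\beta]\le C\varrho^{(k+1-j)\beta/2}\qquad(0\le j\le k).
\]
Let $S:=T_F\wedge\tau_{B_k}\wedge\Theta r^\beta$. Since $\omega\ge1/2$,
\[
g(x)=\EE g(Z_S)\ge(c-\pi_k)\omega^k-2\sum_{j=0}^k\omega^{j-1}\pi_j\ge\omega^k\Bigl(c-C\sum_{l\ge1}(2\varrho^{\beta/2})^l\Bigr).
\]
For small $\varrho$, independent of $k$, the right side is at least $c\,\omega^k/2$. Hence $\osc_{B_{k+1}}u\le(2-c/2)\omega^k=2\omega^{k+1}$.
\end{proof}

\section{Examples}\label{sec-ex}

\emph{Stable factors.} Let $L_i=-(-\Delta)^{\alpha_i/2}$ on $\R^{N_i}$, $0<\alpha_i\le2$. Then (H$_1$)--(H$_3$) hold for the metrics $|x-y|^{\alpha_i/2}$, with $\beta=2$ and $Q=\sum N_i/\alpha_i$. Let $p\ge n$. The Aleksandrov estimate holds for arbitrary rates if $p>n\max_iN_i/\alpha_i$, and for elliptic rates if $p>Q$. In particular, for
\[
\sum_{i=1}^na_i(x)\,(-\partial_i^2)^{\alpha/2}\quad\text{on }\R^n,\qquad0<\alpha\le1,
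\]
it holds for all $p>n/\alpha$, which is the threshold for constant coefficients. For systems driven by independent stable processes on the line, H\"older continuity was proved by Bass and Chen \cite{BC} and, for different indices, by Chaker \cite{Ch}. These papers assume continuous coefficients, but allow non-diagonal matrices. By \cite{BC}, the Harnack inequality can fail under the hypotheses of Theorem \ref{holder}.

\medskip
\emph{Manifolds and fractals.} Two-sided Gaussian bounds imply (H$_1$)--(H$_3$). They hold on complete manifolds with non-negative Ricci curvature and for uniformly elliptic symmetric divergence form operators with measurable coefficients (see \cite{SC}). The hypotheses also hold for Brownian motion on the Sierpi\'nski gasket \cite{BP} and on Sierpi\'nski carpets \cite{BB}, where $2Q$ is the sum of the spectral dimensions. All these factors may be combined with each other and with stable factors. The gasket has spectral dimension less than $2$, so on a product of $n$ gaskets Theorem \ref{main} holds with the Euclidean exponent $p=n$.

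\medskip
\emph{Optimality.} Consider stable factors, $Z_0=0$, and the unit ball $U$. Take the constant rates $a_1=\delta^{\alpha_1}$ and $a_j=1$ for $j>1$, and let $f$ be the indicator of $U\cap\{|x_1|<\delta\}$. Then $I(f)\ge c\,\delta^{\alpha_1/n}$ and $\|f\|_{p,U}=\delta^{N_1/p}$. So Theorem \ref{main}(1) fails for $p<n\max_iN_i/\alpha_i$. With all rates equal to $1$ and $f=1_{B(0,\delta)}$, we see in the same way that Theorem \ref{elliptic} fails for $p<Q$.

Finally, let all $\alpha_i=2$ and $p<n$. We show that both estimates fail for some $\Lambda$-elliptic process. Choose $\theta\in(0,1)$ with $\theta-2+n/p>0$, and define on $\R^n$
\[
u(z):=\Bigl(\sum_j(z_j^2+\delta^2|z|^2)^{1/2}\Bigr)^\theta.
\]
Where $|z_i|$ is maximal, the first derivative of the sum with respect to $z_i$ is bounded away from $0$, and the second is $O(\delta/|z|)$. For a small fixed $\delta$ we thus have $\partial_i^2u\le-c|z|^{\theta-2}$ there. Let $a_i(z):=\Lambda$ for the first $i$ such that $|z_i|$ is maximal, and $a_j(z):=1$ for the other indices. Then $\sum a_i\partial_i^2u\le0$ outside the origin, if $\Lambda$ is large.

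By \cite[Chapter 2]{Kr}, a non-degenerate stochastic equation with bounded Borel coefficients has a weak solution. So there is a controlled process $Z$ starting at $0$ with rates $a_i(Y_t)$, where $Y$ consists of the first coordinates of the $n$ factors. Let $\chi$ be smooth, equal to $0$ near the origin and to $1$ for $|z|\ge1$, and put $u_\ve:=u\,\chi(\cdot/\ve)$ and $S:=\tau_U\wedge1$. By It\^o's formula, an estimate with exponent $p$ would give
\[
\EE u_\ve(Y_S)\le C\ve^{\theta-2}\,\EE\int_0^S1_{\{|Y_t|\le\ve\}}\,dt\le C\ve^{\theta-2+n/p}\longrightarrow0.
\]
This is impossible, since $\EE u(Y_S)>0$.

The product structure and the symmetry of the factors are both needed in Section \ref{sec-net}. Our results do not cover non-diagonal operators, and they do not address uniqueness for the martingale problem.

\end{document}
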